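\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\eL}{\mathscr L}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\AKh}{\operatorname{AKh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hilb}{\operatorname{Hilb}}
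\newcommand{\Br}{\operatorname{Br}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{Ordinary and annular symplectic Khovanov homology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that (i) the symplectic Khovanov homology of Seidel and Smith is isomorphic to Khovanov homology over the integers; and (ii) the symplectic annular Khovanov homology of Hendricks, Mak, and Raghunath is isomorphic to annular Khovanov homology over the integers, compatibly with the winding gradings and with the spectral sequences to the ordinary theories. The main step is to show that the symplectic arc algebra is formal over the integers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Khovanov homology \cite{Kh00} assigns to a link $L\subset S^3$ a bigraded abelian group $\Kh^{j,q}(L)$, computed combinatorially from a diagram. Seidel and Smith \cite{SS06} proposed a geometric counterpart $\Kh_{symp}(L)$. It is the Floer cohomology of two Lagrangian products of spheres in an affine variety, which Manolescu \cite{Man06} identified with an open subset of a Hilbert scheme of points on a surface. Seidel and Smith conjectured that the two invariants agree once the bigrading is collapsed.

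Abouzaid and Smith \cite{AS16,AS19} proved this conjecture over fields of characteristic zero. Their argument rests on a formality criterion which requires inverting every prime. Over $\ZZ$ and over finite fields the comparison has remained open outside special classes, such as quasi-alternating links; see \cite[Section 1.1]{HMR} and, for a recent account, \cite[Section 1]{AHM}. This matters in applications, because the localization spectral sequences for $\Kh_{symp}$ in \cite{SS10,HMR,BLM} have coefficients in finite fields. LePage and Shende \cite{LS25}, building on \cite{ADLSZ}, have shown that a different Floer-theoretic invariant, due to Aganagic, recovers integral Khovanov homology. That invariant is defined in a different manifold, and their theorem does not treat $\Kh_{symp}$.

Our first result is the Seidel--Smith conjecture with integer coefficients.

\begin{theorem}\label{thm:kh}
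For every oriented link $L\subset S^3$ and every $i\in\ZZ$,
\[ \Kh^i_{symp}(L;\ZZ)\simeq\bigoplus_{j-q=i}\Kh^{j,q}(L;\ZZ). \]
The same holds with coefficients in any abelian group.
\end{theorem}

For a link in the complement of an unknotted axis, Asaeda, Przytycki, and Sikora \cite{APS} defined annular Khovanov homology $\AKh^{j,q}(L;k)$. It is the homology of the associated graded of a filtration on the Khovanov complex \cite{Roberts}. Hendricks, Mak, and Raghunath \cite{HMR} constructed a symplectic version $\AKh^i_{symp}(L;k)$ by filtering the Seidel--Smith complex by intersection numbers with a divisor. They proved that it is an annular link invariant with a spectral sequence to $\Kh_{symp}(L)$, and conjectured that in characteristic zero it agrees with the combinatorial theory \cite[Conjecture 3.18]{HMR}. We prove this isomorphism with no restriction on the coefficients.

\begin{theorem}\label{thm:akh}
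For every oriented annular link $L$ and all $i,k\in\ZZ$,
\[ \AKh^i_{symp}(L;k;\ZZ)\simeq\bigoplus_{j-q=i}\AKh^{j,q}(L;k;\ZZ). \]
These isomorphisms extend to an isomorphism between the spectral sequences $\AKh_{symp}(L)\rightrightarrows\Kh_{symp}(L)$ and $\AKh(L)\rightrightarrows\Kh(L)$. The same holds with coefficients in any abelian group.
\end{theorem}

In particular, in characteristic zero $\AKh_{symp}$ agrees with the earlier annular invariant of Mak and Smith \cite{MS22} wherever the latter is defined.

\subsection{Formality over the integers}

Let $\cY_{n,m}$ be the horizontal Hilbert scheme of $n$ points on the $A_{m-1}$ Milnor fibre, with $m\ge 2n$. The Seidel--Smith manifold is $\cY_{n,2n}$. Each crossingless matching with $n$ arcs gives a compact Lagrangian in $\cY_{n,m}$. Let $\cB_m$ be the full subcategory of the integral Fukaya category on these Lagrangians, so that $\cB_{2n}$ is the symplectic arc algebra. Both theorems above follow from the next one.

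\begin{theorem}\label{thm:formal}
For all $m\geq 2n$, the $A_\infty$-category $\cB_m$ is formal over $\ZZ$. It is quasi-isomorphic to the generalized Khovanov arc algebra $H_{n,m}$.
\end{theorem}

The rational version of this statement is due to Abouzaid and Smith for $m=2n$ and to Mak and Smith \cite{MS22} in general, and we use it as an input. It says that the obstructions to integral formality vanish rationally. Some geometric input of this kind is to be expected, since Barmeier and Wang \cite{BW} showed that extended arc algebras are in general not intrinsically formal.

Our approach is to let $m$ tend to infinity. The algebras $H_{n,m}$ then exhaust a Koszul algebra $K$, and we prove that the obstruction groups of $K$ inject into their complexifications (Theorem~\ref{thm:torsion}). Following \cite{BW}, we study these groups on the Koszul dual side. There the question becomes whether derivations lift from torsion coefficients to characteristic zero. We show that the derivations in question are determined by their action on the cohomology of a Grassmannian, and that they are combinations of the vector fields $\sum_i t_i^{l+1}\partial/\partial t_i$, which do lift. The use of torsion-free Hochschild cohomology to propagate formality goes back to Kaledin and Lunts \cite{Kaledin,Lunts}, and the reduction to the Grassmannian is modelled on Soergel's Struktursatz \cite{Soergel}.

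Two short arguments then give the link invariants. For Theorem~\ref{thm:kh}, we show that the action of a braid on a matching is determined by the action of the Artin generators on objects, so that no formality statement for bimodules is needed. For Theorem~\ref{thm:akh}, we show that the winding filtration is the canonical filtration attached to a semi-orthogonal decomposition. The idea of relating the annular and ordinary theories through such a decomposition is due to Mak and Smith \cite{MS22}.

\subsection{Equivariant theories}

By Theorems~\ref{thm:kh} and \ref{thm:akh}, the groups $\Kh_{symp}$ and $\AKh_{symp}$ may be replaced by their combinatorial counterparts in the spectral sequences of \cite{SS10,HMR,BLM}. In the other direction, the localization theorem of Stoffregen and Zhang \cite{SZ} (see also \cite{BPS}) is the combinatorial form of the following statement, which therefore follows at once.

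\begin{corollary}
Let $p$ be prime, and let $L$ be a $p$-periodic link with annular quotient $\overline L$. There is a spectral sequence
\[ \Kh_{symp}(L;\FF_p)\otimes\theta^{-1}H^*(B\ZZ_p;\FF_p)\rightrightarrows \AKh_{symp}(\overline L;\FF_p)\otimes\theta^{-1}H^*(B\ZZ_p;\FF_p). \]
\end{corollary}

For $p=2$ this is \cite[Theorem 1.5]{HMR}, and for odd $p$ it is the statement of \cite[Conjecture 1.6]{HMR}. Bao, Lawson, and Mak \cite{BLM} have recently developed geometric localization for odd $p$ and applied it to periodic links.

We do not show that our isomorphisms are equivariant or natural under cobordisms, so we do not identify the spectral sequence above with a geometric one. Nor do we compare the quantum grading with a grading defined by a non-commutative vector field, which is the supplementary clause of \cite[Conjecture 3.18]{HMR}.

\subsection*{Organization} Section~\ref{sec:background} collects the results we use from the literature. Section~\ref{sec:torsion} is purely algebraic and proves the statement about obstruction groups. We prove Theorems~\ref{thm:formal}, \ref{thm:kh}, and \ref{thm:akh} in Sections~\ref{sec:formal}, \ref{sec:kh}, and \ref{sec:akh} respectively.

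\subsection*{Conventions}
\begin{itemize}
\item Coefficients are $\ZZ$ unless stated otherwise. Links are denoted by $L$ and Lagrangians by $\eL$.
\item Crossing and grading conventions are those of \cite{AS19}. As in \cite{HMR}, a strip contributing to $CF(\eL_0,\eL_1)$ has $u(s,0)\in\eL_0$, $u(s,1)\in\eL_1$, and its output at $s=-\infty$.
\item An essential circle has annular degree $k=-1$ if labelled $1$, and $k=+1$ if labelled $x$. Thus the Khovanov differential does not decrease $k$, in agreement with the winding grading of \cite{HMR}. The opposite sign is also common.
\end{itemize}

\section{Background}\label{sec:background}

In this section we fix notation and state the results on which our arguments depend. The integer $n\geq1$ is fixed throughout.

\subsection{Extended arc algebras}

A \emph{weight} is a labelling of $\{1,2,\dots\}$ by $\vee$ and $\wedge$ in which $\vee$ occurs exactly $n$ times. Let $\Lambda$ be the set of weights. If the labels $\vee$ are at $k_1<\dots<k_n$, we identify the weight with the partition having parts $k_i-i$. We write $a\subseteq b$ for inclusion of partitions and $|a|$ for size.

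Repeatedly joining neighbouring pairs $\vee\wedge$, ignoring points already joined, turns a weight $a$ into a crossingless matching with $n$ arcs, which we also call $a$. Let $\Lambda_m$ be the set of weights whose arcs have their endpoints in $\{1,\dots,m\}$. Write $a\preceq\lambda$ if $\lambda$ is obtained from $a$ by exchanging the labels at the ends of some of its arcs; this implies $a\subseteq\lambda$. If exactly one arc is reversed, $a$ and $\lambda$ are \emph{adjacent}, and their sizes then have opposite parity.

The extended arc algebra $K=\bigoplus e_aKe_b$ of Brundan and Stroppel \cite{BS1} has a $\ZZ$-basis of triples $(a,\lambda,b)\in e_aKe_b$ with $a\preceq\lambda\succeq b$. The degree of a triple is the total number of arcs of $a$ and of $b$ reversed in $\lambda$. One views the triple as an orientation of the diagram formed by $a$ and the reflection of $b$, with anticlockwise circles labelled $1$ and clockwise circles labelled $x$. Multiplication is by surgery, and $(a,\lambda,b)\mapsto(b,\lambda,a)$ is an anti-automorphism. Put
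\[ H_{n,m}=\bigoplus_{a,b\in\Lambda_m}e_aKe_b,\qquad P_a=Ke_a, \]
and let $S_a$ be the rank one quotient of $P_a$. Then $H_{n,2n}$ is Khovanov's arc algebra $H_n$ \cite{Kh02}. We use the following facts from \cite[Sections 4--6]{BS1} and \cite[Sections 4--5]{BS2}.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} We have $e_aKe_a=\ZZ[x_\gamma]/(x_\gamma^2)$, with one generator of degree two for each arc $\gamma$ of $a$. If $e_aKe_b\neq0$, it is generated over $e_aKe_a$, and also over $e_bKe_b$, by its basis element $1_{ab}$ of lowest degree. Taking the coefficient of $\prod_\gamma x_\gamma$ in a product defines a perfect pairing $e_aKe_b\otimes e_bKe_a\to\ZZ$.

\item\label{K2} The degree one part has a basis of \emph{arrows} $\alpha_{ab}=1_{ab}$, for $a,b$ adjacent. If $a\neq c$, then $\alpha_{ab}\alpha_{bc}$ is $0$ or $1_{ac}$. The product $\alpha_{ab}\alpha_{ba}$ is the sum of the $x_\gamma$ over the one or two arcs of $a$ which are not arcs of $b$.

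\item\label{K3} If $\Gamma\subseteq\Lambda$ is closed upwards, the triples $(a,\lambda,b)$ with $\lambda\in\Gamma$ span the ideal $J_\Gamma$ generated by the $e_\lambda$, $\lambda\in\Gamma$. The product $(a,\lambda,\lambda)(\lambda,\lambda,b)$ is $(a,\lambda,b)$ plus terms with larger middle weight. These ideals filter $P_a$ by shifts of the cell modules $V(\lambda)$, $\lambda\succeq a$, with $V(a)$ at the top.

\item\label{K4} For a rectangular partition $\rho$, let $K(\rho)$ be the quotient of $K$ by the ideal of the weights $\lambda\not\subseteq\rho$. This is a finite extended arc algebra. Over every field it is quasi-hereditary and Koszul.

\item\label{K5} Work over a field, and let $a\subsetneq\rho$. Then the projective $K(\rho)e_a$ has the form $G(P)$, where $P$ is a projective generated in degree zero over a smaller extended arc algebra and $G$ is an exact functor. The functor $G$ sends an indecomposable injective with socle in degree $d$ to an indecomposable injective with socle $S_c$ in degree $d+2$, for some $c\neq\rho$.
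\end{enumerate}

In \ref{K5}, $G$ is the projective functor which inserts an arc at a neighbouring pair $\vee\wedge$ of $a$. The statement combines the description of $G$ on projectives with the fact that $G$ commutes with duality up to shift \cite[Section 4]{BS2}.

\subsection{The Koszul dual}

Any bounded portion of the bar complex of $K$ agrees with that of $K(\rho)$ for large $\rho$. Since \ref{K4} holds over every field, $K$ is Koszul over $\ZZ$, and in particular quadratic. Its quadratic dual $T=\bigoplus\Ext_K(S_a,S_b)$ is Koszul and free of finite rank over $\ZZ$ in each degree and at each pair of weights. It is generated by arrows dual to the $\alpha_{ab}$. Put
\[ T(\rho)=\bigoplus_{a,b\subseteq\rho}e_aTe_b,\qquad C(\rho)=e_\rho Te_\rho . \]
Passing to the quotient of a quasi-hereditary algebra by an ideal in a heredity chain does not change $\Ext$ groups between modules over the quotient \cite{CPS}. Hence $T(\rho)$ is the Koszul dual of $K(\rho)$.

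Let $\square$ be the rectangle with $n$ rows and $s$ columns. For $a\subseteq\square$, let $X_a$ be the Schubert variety of dimension $|a|$ in the Grassmannian $X_\square=Gr(n,n+s)$. Let $\IH_a$ be its complex intersection cohomology, graded to lie in degrees $-|a|,\dots,|a|$. Modules over $K(\square)\otimes\CC$ are Schubert-constructible perverse sheaves on $X_\square$ \cite{Stroppel,BS3}. So by \cite[Sections 3.3--3.4]{BGS} there is an isomorphism of graded algebras, respecting the idempotents,
\begin{equation}\label{eq:soergel}
T(\square)\otimes\CC\simeq\bigoplus_{a,b\subseteq\square}\Hom_{H^*(X_\square;\CC)}(\IH_a,\IH_b).
\end{equation}
For a rectangle $\rho\subseteq\square$ the variety $X_\rho$ is a Grassmannian, so $C(\rho)$ is a lattice in $H^*(X_\rho;\CC)$. In particular it is commutative.

For an abelian group $M$, write $\HH^{i,d}(K;M)$ for Hochschild cohomology with coefficients in $K\otimes M$, in Hochschild degree $i$ and internal degree $d$, and similarly for $T$. The Koszul bimodule resolutions of $K$ and $T$ lead to the same complex, with terms $\prod_{a,b}e_aK_ie_b\otimes e_bT_je_a\otimes M$. As in \cite{Keller} and \cite[Section 4.1]{BW}, this gives isomorphisms, natural in $M$,
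\begin{equation}\label{eq:keller}
\HH^{j,2-j}(K;M)\simeq\HH^{2,j-2}(T;M).
\end{equation}
Adjacent weights have sizes of opposite parity, so these groups vanish for odd $j$. For the same reason the automorphism $y\mapsto(-1)^{\deg y}y$ is inner, so the graded and ungraded sign conventions give the same groups.

\subsection{Floer theory in horizontal Hilbert schemes}\label{subsec:floer}

For a finite set $\tau\subset\CC$, let $p_\tau(z)=\prod_{t\in\tau}(z-t)$ and
\[ A_\tau=\{xy=p_\tau(z)\}\subset\CC^3,\qquad \cY_{n,\tau}=\Hilb^{n,hor}(A_\tau). \]
The latter is the affine variety of length $n$ subschemes whose projection to the $z$-line also has length $n$. A \emph{matching} $c$ consists of $n$ disjoint arcs in $\CC$ which meet $\tau$ exactly in their endpoints. It determines a Lagrangian $\eL_c\simeq(S^2)^n$, the product of the spheres $\{|x|=|y|\}$ lying over its arcs. Here we use an exact K\"ahler form which is the product form near the Lagrangians under consideration \cite{Man06,AS16}. These Lagrangians are exact, spin, and gradable, so they define objects of the Fukaya category over $\ZZ$ \cite{Seidel}. Outside a compact set, our Floer data use the standard complex structure and have no Hamiltonian term.

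Write $\cY_{n,m}$ for the case $\tau=\{1,\dots,m\}$. For $a\in\Lambda_m$ we draw the arcs of $a$ in the upper half-plane, and write $\bar a$ for their reflection in the real axis. Let $\cB_m$ be the full subcategory with objects $\eL_a$, $a\in\Lambda_m$. If $a\in\Lambda_{2n}$ has no arc joining $i$ to $i+1$, let $a^i$ be the adjacent matching which joins $i$ to $i+1$ and joins their former partners to each other.

\begin{theorem}[Abouzaid--Smith \cite{AS19}]\label{thm:AS}
Let $m=2n$.
\begin{enumerate}
\item Over $\ZZ$, the cohomology of $\cB_{2n}$ is isomorphic to $H_n$, with $\eL_a$ corresponding to $e_a$.
\item The half-twist $\sigma_i$ acts on the Fukaya category, taking $\eL_c$ to $\eL_{\sigma_ic}$ up to shift. If $a$ has no arc joining $i$ to $i+1$, then over any field $\sigma_i\eL_a$ is, up to shift, the cone of a morphism from a shift of $\eL_{a^i}$ to $\eL_a$.
\item Theorem~\ref{thm:kh} holds with coefficients in $\QQ$.
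\end{enumerate}
\end{theorem}

Part (1) is proved in \cite[Sections 5--6]{AS19}. Part (2) is the exact triangle of \cite[Section 7 and Appendix]{AS19} evaluated on $\eL_a$; that triangle does not require characteristic zero (compare \cite[Section 1.1]{HMR}).

\begin{theorem}[Mak--Smith \cite{MS22}]\label{thm:MS}
For all $m\geq2n$ and suitable gradings of the $\eL_a$, the category $\cB_m\otimes\QQ$ is quasi-isomorphic to $H_{n,m}\otimes\QQ$, with $\eL_a$ corresponding to $e_a$.
\end{theorem}

Mak and Smith prove formality of a larger symplectic extended arc algebra, and identify its cohomology, in establishing \cite[Theorem 1.1]{MS22}. Theorem~\ref{thm:MS} is the restriction of their result to the compact Lagrangians.

Finally, we recall the annular theory from \cite[Section 3]{HMR}. Fix $o\in\CC\setminus\tau$, and let $D_o\subset\cY_{n,\tau}$ be the divisor $\{\prod_i(z_i-o)=0\}$. Take the Floer data to be standard near $D_o$, so that curves meet $D_o$ positively. For matchings $c_0,c_1$ avoiding $o$, the generators of $CF(\eL_{c_0},\eL_{c_1})$ have a relative \emph{winding grading}, which a strip $u$ raises by $2\,u\cdot D_o$. This filters the complex.

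When $|\tau|=2n$, the pair $(c_0,c_1)$ is a bridge diagram of an annular link $L$. Up to shift, the cohomology of the complex is $\Kh_{symp}(L)$ and that of its associated graded is $\AKh_{symp}(L)$ \cite[Section 3.5]{HMR}. The winding grading is made absolute by requiring the ranks of $\AKh_{symp}(L;k)$ to be symmetric under $k\mapsto-k$.

\section{Hochschild cohomology of the extended arc algebra}\label{sec:torsion}

In this section we prove the following theorem.

\begin{theorem}\label{thm:torsion}
For every $j\geq3$, the map $\HH^{j,2-j}(K;\ZZ)\to\HH^{j,2-j}(K;\CC)$ is injective.
\end{theorem}

\subsection{The double centralizer property}

\begin{lemma}\label{lem:dc}
Let $\rho$ be a rectangle, and put $N=e_\rho T(\rho)$.
\begin{enumerate}
\item For every field $\FF$, the algebra $C(\rho)\otimes\FF$ is local and Frobenius.
\item For every abelian group $M$, right multiplication identifies $T(\rho)\otimes M$ with $\Hom_{C(\rho)}(N,N\otimes M)$.
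\end{enumerate}
In particular, $z\mapsto ze_\rho$ identifies the centre of $T(\rho)$ with $C(\rho)$.
\end{lemma}

\begin{proof}
We first work over a field. Let $E_a$ and $Q_a$ be the simple and projective $T(\rho)$-modules. Consider the Koszul complex with terms $\bigoplus_be_aK(\rho)_ie_b\otimes e_bT(\rho)_je_c$. Its cohomology at $(i,j)$ is the part of $\Ext^i_{T(\rho)}(E_a,Q_c)$ of internal degree $j-i$. It is also the multiplicity of $S_c$, in degree $i-j$, in the socle of the $j$-th term of the minimal injective resolution of $K(\rho)e_a$.

Let $a\neq\rho$, and write $K(\rho)e_a=G(P)$ as in \ref{K5}. The same description, applied to $P$, shows that the $j$-th term of its minimal injective resolution has socle in degrees at least $-j$. Applying $G$ gives an injective resolution of $K(\rho)e_a$ whose $j$-th term has socle in degrees at least $2-j$, and in whose socles $S_\rho$ does not occur. Therefore
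\begin{equation}\label{eq:vanish}
\Ext^i_{T(\rho)}(E_a,Q_c)=0\qquad\text{if }a\neq\rho\text{ and either }i\leq1\text{ or }c=\rho.
\end{equation}

Let $I$ be the injective hull of $E_\rho$. By \eqref{eq:vanish}, all terms of the minimal injective resolution of $Q_\rho$ are sums of copies of $I$. This resolution is finite, because $K(\rho)$ is finite-dimensional. If it had positive length, its last differential would be a surjective matrix with entries in the nilpotent radical of $\End(I)$, which is impossible. So $Q_\rho\simeq I$, and (1) follows.

Again by \eqref{eq:vanish}, every $Q_c$ is the kernel of a map between sums of copies of $I$. The functor $X\mapsto e_\rho X$ is bijective on homomorphisms into $I$, hence also on homomorphisms into $Q_c$. This proves (2) when $M$ is a field. In other words, the complex of finitely generated free abelian groups
\[ 0\to T(\rho)\to\End_\ZZ(N)\to\Hom_\ZZ(C(\rho)\otimes N,N) \]
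is exact modulo every prime. It therefore remains exact after tensoring with any $M$.

The last statement follows from (2), since $C(\rho)$ is commutative.
\end{proof}

\subsection{The centre}

For rectangles $\rho\subseteq\square$, multiplication of central elements by $e_\rho$ now defines a ring map $C(\square)\to C(\rho)$. Under \eqref{eq:soergel}, it is induced by restriction from $X_\square$ to $X_\rho$. Let $s_a\in H^{2|a|}$ be the Schubert classes. Then $[X_a]=s_{a^\vee}$ in $H^*(X_\rho)$, where $a^\vee$ is the complement of $a$ in $\rho$.

\begin{lemma}\label{lem:centre}
The isomorphism \eqref{eq:soergel} may be chosen so that $C(\rho)=H^*(X_\rho;\ZZ)$ for every rectangle $\rho\subseteq\square$.
\end{lemma}

\begin{proof}
\emph{Step 1: $C(\square)$ is spanned by multiples of Schubert classes.} Call a path $a\to b\to c$ a \emph{peak} if $b$ is larger than both $a$ and $c$. By \ref{K3}, the products $\alpha_{ab}\alpha_{bc}$ along the peaks from $a$ to $c$ form part of a $\ZZ$-basis of $e_aK_2e_c$. Dually, in $T$ each peak is an integral combination of paths $a\to b'\to c$ which are not peaks, and these have $|b'|<|b|$. Iterating, we see that $C(\square)$ is spanned by paths which descend from $\square$ to some $a$ and then ascend to $\square$.

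Each half of such a path has length at most $|\square|-|a|$. By \eqref{eq:soergel}, nonzero maps between $\IH_\square$ and $\IH_a$ have degree at least $|\square|-|a|$. So a nonzero path of this kind has degree exactly $2(|\square|-|a|)$. As it factors through $\IH_a$, it is annihilated by the kernel of $H^*(X_\square)\to H^*(X_a)$, and hence lies in the span of the classes $[X_b]$ with $b\subseteq a$. By degree it is a multiple of $[X_a]$. Thus $C(\square)=\bigoplus_a\ZZ\,r_as_a$ for some $r_a\in\CC^*$.

\emph{Step 2: $C(\square)\to C(\rho)$ is surjective.} It suffices to check this over each $\FF_p$. Put $C=C(\rho)\otimes\FF_p$, and let $C'\subseteq C$ be the image. Let $N=e_\square Te_\rho\otimes\FF_p$. By Lemma~\ref{lem:dc}(2), $\End_{C'}(N)=C$. In particular $N$ is a faithful module over the local Frobenius algebra $C$, so it contains a free module of rank one. By \eqref{eq:soergel} we have $\dim N=\dim C$, so $N\simeq C$.

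Now $\End_{C'}(C)\simeq(C\otimes_{C'}C)^*$ has dimension $\dim C$, so multiplication $C\otimes_{C'}C\to C$ is an isomorphism. Reducing modulo the maximal ideal $\mathfrak m$ of $C'$ gives $\dim C/\mathfrak mC=1$. By Nakayama's lemma, $C'=C$.

\emph{Step 3: the scalars.} By the first two steps, $C(\rho)=\bigoplus_{a\subseteq\rho}\ZZ\,r_as_a$. This ring is Frobenius modulo every prime, so the pairing into its top degree is perfect. Hence
\[ r_a\,r_{a^\vee}=\pm r_\rho\qquad\text{for all }a\subseteq\rho\subseteq\square, \]
with the complement taken in $\rho$. Compose \eqref{eq:soergel} with an automorphism multiplying degree $j$ by $t^j$, for suitable $t\in\CC^*$, to arrange that $r_{(1)}=1$.

A rectangle with more than one box splits into two smaller complementary rectangles, so $r_\rho=\pm1$ for all rectangles, by induction. For general $a$, let $\rho$ be the smallest rectangle containing $a$. Then $a^\vee$ fits in a smaller rectangle, and induction gives $r_a=\pm1$.
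\end{proof}

\subsection{Derivations}

Let $R$ be the ring of symmetric polynomials in $\ZZ[t_1,\dots,t_n]$, graded by polynomial degree, and let $h_r$ be the complete symmetric polynomials. Put
\[ I_N=(h_r:r\geq N)=(h_N,\dots,h_{N+n-1}). \]
By Lemma~\ref{lem:centre}, $C(\rho)=R/I_N$ when $\rho\subseteq\square$ has $n$ rows and $N-1$ columns. Define
\[ \partial_l=\sum_it_i^{l+1}\frac{\partial}{\partial t_i},\qquad W_d=\bigoplus_{l=0}^{n-1}R_{d-l}\,\partial_l,\qquad \delta=t_1\cdots t_n\prod_{i<j}(t_i-t_j). \]
The polynomial $\delta$ is primitive, so it acts injectively on $\ZZ[t_1,\dots,t_n]\otimes M$ for every $M$. Since $\det(t_i^{l+1})=\pm\delta$, the group $W_d\otimes M$ embeds in the group of derivations $R\to R\otimes M$.

\begin{lemma}\label{lem:log}
There is an $N_0=N_0(n,d)$ with the following property. Let $\xi\colon R\to R\otimes M$ be a derivation of degree $d$ such that $\xi(I_N)\subseteq I_N\otimes M$ for $N=N_0$ and $N=N_0+1$. Then $\xi\in W_d\otimes M$.
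\end{lemma}

\begin{proof}
The ring $\ZZ[t_1,\dots,t_n][\delta^{-1}]$ is \'etale over $R$, so $\xi$ extends to it. Write $\xi(t_i)=\varphi_it_i$ and $\chi_i=\prod_{j\neq i}(t_i-t_j)$. Recall that $h_N=\sum_it_i^{N+n-1}/\chi_i$.

By hypothesis $\xi(h_N)=\sum_{l=0}^{n-1}f_{N,l}h_{N+l}$ with $f_{N,l}\in R_{d-l}\otimes M$. Setting $f_N(u)=\sum_lf_{N,l}u^l$, we obtain
\[ \sum_it_i^{N+n-1}\cdot\frac{\delta^3}{\chi_i}\Big((N+n-1)\varphi_i-\frac{\xi(\chi_i)}{\chi_i}-f_N(t_i)\Big)=0. \]
The factor multiplying $t_i^{N+n-1}$ is a polynomial whose degree depends only on $n$ and $d$. For large $N$, no monomial can therefore occur in two of the summands, and each bracket vanishes. Subtracting the equations for $N$ and $N+1$ gives $\varphi_i=f_{N+1}(t_i)-f_N(t_i)$. Thus $\xi=\sum_l(f_{N+1,l}-f_{N,l})\partial_l$.
\end{proof}

\begin{proposition}\label{prop:hh1}
Fix $d\geq1$, and let $\square$ have $n$ rows and sufficiently many columns. For $M=\ZZ$, $\CC$, or $\CC/\ZZ$, restriction to the centre gives an isomorphism
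\[ \HH^{1,2d}(T(\square);M)\simeq W_d\otimes M. \]
\end{proposition}

\begin{proof}
Represent a class by a derivation $D\colon T(\square)\to T(\square)\otimes M$ which kills the idempotents. It takes central elements to central elements, so by Lemma~\ref{lem:dc} it induces a derivation $C(\square)\to C(\square)\otimes M$. Inner derivations induce zero. If $\square$ has at least $n+d$ columns, the induced derivation lifts uniquely to a derivation $\xi$ of $R$ of degree $d$. If $z$ is central and $ze_\rho=0$, then $D(z)e_\rho=0$. So $\xi$ preserves $I_{N_0}$ and $I_{N_0+1}$ once $\square$ is wide enough, and $\xi\in W_d\otimes M$ by Lemma~\ref{lem:log}.

Suppose that $\xi=0$. Then the restriction of $D$ to $e_\square T(\square)$ is $C(\square)$-linear. By Lemma~\ref{lem:dc}(2), it is right multiplication by some $v\in T(\square)\otimes M$. For $y\in e_\square T(\square)$ and $w\in T(\square)$,
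\[ yD(w)=D(yw)-D(y)w=y(wv-vw). \]
By the same lemma $D(w)=wv-vw$, so $D$ is inner. This proves injectivity.

Next let $M=\CC$ and $\xi\in W_d\otimes\CC$. Suppose $a$ has its labels $\vee$ at $k_1<\dots<k_n$. Then $X_a$ is resolved by the variety of flags $V_1\subset\dots\subset V_n$ with $\dim V_i=i$ and $V_i\subseteq\CC^{k_i}$. This is an iterated projective bundle, with cohomology ring
\[ \CC[t_1,\dots,t_n]\big/\big(h_r(t_1,\dots,t_i):1\le i\le n,\ r>k_i-i\big). \]
In any number of variables, with $p_\nu$ denoting the power sums, we have
\[ \partial_lh_r=(r+l)h_{r+l}-\sum_{\nu=1}^lp_\nu h_{r+l-\nu}. \]
Hence $\xi$ acts on this cohomology ring. By the decomposition theorem, a shift of $\IH_a$ is a direct summand of the ring as a graded $R$-module. Compressing $\xi$ to that summand gives an operator $\nabla$ on $\IH_a$ with $\nabla(fv)=\xi(f)v+f\nabla v$ for $f\in R$. Then $\phi\mapsto\nabla\phi-\phi\nabla$ is a derivation of the algebra \eqref{eq:soergel} inducing $\xi$. This proves surjectivity for $M=\CC$.

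Surjectivity for $M=\CC/\ZZ$ follows, since $W_d\otimes\CC\to W_d\otimes\CC/\ZZ$ is onto. Finally, if $\xi\in W_d$, its complex lift maps to zero in $\HH^{1,2d}(T(\square);\CC/\ZZ)$, by injectivity. It therefore comes from an integral class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
By \eqref{eq:keller}, we must show that $\HH^{2,2d}(T;\ZZ)\to\HH^{2,2d}(T;\CC)$ is injective for $d\geq1$. For wide $\square$, Proposition~\ref{prop:hh1} shows that $\HH^{1,2d}(T(\square);\CC)\to\HH^{1,2d}(T(\square);\CC/\ZZ)$ is onto. The long exact sequence of $0\to\ZZ\to\CC\to\CC/\ZZ\to0$ then gives the desired injectivity for $T(\square)$.

The Hochschild complex of $T$ is the inverse limit of those of the $T(\square)$, along surjective maps. By Proposition~\ref{prop:hh1}, the restriction maps between the groups $\HH^{1,2d}(T(\square);\ZZ)$ are eventually isomorphisms. So the $\varprojlim^1$ term in the Milnor sequence vanishes, and
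\[ \HH^{2,2d}(T;\ZZ)=\varprojlim\HH^{2,2d}(T(\square);\ZZ). \]
A class which dies over $\CC$ has zero image in all sufficiently late terms of this system, and is therefore zero.
\end{proof}

\section{The symplectic arc algebra over the integers}\label{sec:formal}

In this section we assemble the categories $\cB_m$ into a single category, identify its cohomology with $K$, and prove Theorem~\ref{thm:formal}.

\subsection{Adding unmatched points}\label{subsec:limit}

\begin{lemma}\label{lem:local}
Let $U\subseteq\CC$ be a simply connected domain, and suppose that $\tau\cap U=\tau'\cap U$. Then any finite set of matchings contained in $U$ spans quasi-isomorphic subcategories of the Fukaya categories of $\cY_{n,\tau}$ and $\cY_{n,\tau'}$. If $o\in U$ and the matchings avoid $o$, the quasi-isomorphism may be chosen to respect the filtrations by intersection with $D_o$, and to induce a quasi-isomorphism of associated gradeds.
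\end{lemma}

\begin{proof}
Choose a holomorphic square root $g$ of $p_{\tau'}/p_\tau$ on $U$. The map $(x,y,z)\mapsto(gx,gy,z)$ identifies the open subsets of the two Hilbert schemes consisting of subschemes supported over $U$. Call this Stein manifold $\cY^U$. The identification preserves each $\eL_c$ and the divisor $D_o$.

Choose Floer data which are standard outside a compact set $Z\subset\cY^U$ containing the Lagrangians. For every polynomial $q$, the function $\max_i|q(z_i)|$ is plurisubharmonic. By the maximum principle, every Floer solution is supported over the polynomial hull of the projection of $Z$ to $\CC$. This hull is a compact subset of $U$, since $U$ is simply connected. So both categories are computed in $\cY^U$, where the maximum principle again confines solutions to a fixed compact set.

The two computations differ only in the choice of exact K\"ahler form. All the $\eL_c$ are Lagrangian along the linear path between the two forms, and they are exact because they are simply connected. Moser's argument and Hamiltonian isotopy invariance now give the quasi-isomorphism. The divisor $D_o$ is a smooth complex hypersurface disjoint from the Lagrangians, so the Moser isotopy may be chosen to preserve it, and the Hamiltonian isotopies may be chosen to avoid it.
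\end{proof}

When $m=2n$, the Lagrangians $\eL_b$ and $\eL_{\bar b}$ are related by handleslides, and so are isomorphic objects up to shift \cite{SS06}. The same is true for all $m$, by Lemma~\ref{lem:local} applied to a domain containing $b\cup\bar b$ but no unmatched points.

The Lagrangians $\eL_a$ and $\eL_{\bar b}$ meet transversely. An intersection point is a set of $n$ critical points containing one endpoint of each arc of $a$ and one endpoint of each arc of $b$. Marking these points by $\vee$ gives a bijection
\begin{equation}\label{eq:generators}
\eL_a\cap\eL_{\bar b}\longleftrightarrow\{\lambda:a\preceq\lambda\succeq b\}.
\end{equation}
By Theorem~\ref{thm:MS}, the Floer differential vanishes over $\QQ$, and hence over $\ZZ$. So $HF^*(\eL_a,\eL_b)$ is free abelian of the same rank as $e_aKe_b$, and $\cB_m$ has a minimal model over $\ZZ$.

Lemma~\ref{lem:local} gives cohomologically fully faithful functors $\cB_m\to\cB_{m+1}$. After a formal diffeomorphism of its target, such a functor between minimal categories is the inclusion of a full subcategory. Making these changes one at a time, we obtain a minimal $A_\infty$-category $\cB=\bigcup_m\cB_m$ with objects indexed by $\Lambda$. Let $B$ be its cohomology, with $e_aBe_b=HF^*(\eL_a,\eL_b)$.

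\subsection{The cohomology ring}

The ring $e_aBe_a=H^*((S^2)^n)$ is generated by $n$ primitive classes of degree two and square zero, unique up to sign. We call these the \emph{spherical classes}.

\begin{lemma}\label{lem:adjacent}
Let $a,b$ be adjacent, and let $g_{ab}$ generate the degree one part of $e_aBe_b$. Then $g_{ab}$ generates $e_aBe_b$ over $e_aBe_a$, and also over $e_bBe_b$. The product $g_{ab}g_{ba}$ is a signed sum of one or two distinct spherical classes.
\end{lemma}

\begin{proof}
If $a$ and $b$ match the same $2n$ points, apply Lemma~\ref{lem:local} to discard the other points, and use Theorem~\ref{thm:AS}(1) together with \ref{K1} and \ref{K2}.

Otherwise $a$ and $b$ share $n-1$ arcs, and their remaining arcs meet at a single endpoint. Then $\eL_a$ and $\eL_b$ meet cleanly along one copy of $\{pt\}\times(S^2)^{n-1}$. By exactness, their Floer cohomology is the cohomology of this intersection \cite{Pozniak}, and the two module structures are given by restriction. By Poincar\'e duality in Floer cohomology, $g_{ab}g_{ba}$ is dual to the intersection up to sign, so it is a spherical class.
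\end{proof}

\begin{proposition}\label{prop:ring}
There is an isomorphism of graded rings $K\simeq B$ respecting the idempotents.
\end{proposition}

\begin{proof}
Fix $m$. By Theorem~\ref{thm:MS}, we may regard the cohomology of $\cB_m$ as a lattice in $H_{n,m}\otimes\RR$. Choose the signs of the generators so that $g_{ab}=r_{ab}\alpha_{ab}$ with $r_{ab}>0$. The only square-zero elements of degree two in $e_aKe_a\otimes\RR$ are multiples of the $x_\gamma$. So the spherical classes are $\pm\kappa_{a,\gamma}x_\gamma$ for some $\kappa_{a,\gamma}>0$.

Let $a,b\in\Lambda_m$ be adjacent. Comparing Lemma~\ref{lem:adjacent} with \ref{K2} shows that $\kappa_{a,\gamma}=r_{ab}r_{ba}$ for each arc $\gamma$ of $a$ which is not an arc of $b$, and likewise with $a$ and $b$ exchanged. If $\gamma$ is a common arc, then $\kappa_{a,\gamma}x_\gamma g_{ab}$ and $\kappa_{b,\gamma}g_{ab}x_\gamma$ both generate the intersection of the lattice with the line $\RR x_\gamma\alpha_{ab}$. So $\kappa_{a,\gamma}=\kappa_{b,\gamma}$.

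Removing one box at a time joins any $a\in\Lambda_m$ to the empty partition through adjacent weights in $\Lambda_m$. The empty partition is the nested matching, and any two of its consecutive arcs are the two arcs changed in passing to some adjacent weight. Thus all the $\kappa_{a,\gamma}$ are equal. Rescaling by the grading, we may assume that they equal one. Then $e_aBe_a=e_aKe_a$ and $r_{ab}r_{ba}=1$.

Now suppose that $a\neq c$ and $\alpha_{ab}\alpha_{bc}=1_{ac}$. By \ref{K1} there is a $y\in e_cKe_c$ with $1_{ac}\,y\,1_{ca}=\prod_\gamma x_\gamma$. Then also
\[ (g_{ab}g_{bc})\,y\,(g_{cb}g_{ba})=\prod_\gamma x_\gamma, \]
so $g_{ab}g_{bc}=r_{ab}r_{bc}1_{ac}$ is primitive in $B$. It follows that $r_{ab}r_{bc}$ does not depend on $b$. We have shown that $\alpha_{ab}\mapsto g_{ab}$ respects every quadratic relation of $K$ whose weights lie in $\Lambda_m$, and takes each $x_\gamma$ that is a combination of loops in $\Lambda_m$ to a spherical class.

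The signs of the $g_{ab}$ may depend on $m$. However, each of these conditions involves only finitely many signs, and holds for all large $m$. By compactness of a product of two-element sets, one choice of signs satisfies all of them. As $K$ is quadratic, we obtain a homomorphism $K\to B$ which is bijective on each $e_aKe_a$. It preserves the perfect pairings of \ref{K1}, so it maps $e_aKe_b$ isomorphically onto a direct summand of $e_aBe_b$. The latter is free of the same rank, so the map is onto.
\end{proof}

\subsection{Formality}

Theorem~\ref{thm:formal} follows from the next statement by restricting to full subcategories.

\begin{theorem}\label{thm:limitformal}
The $A_\infty$-category $\cB$ is isomorphic over $\ZZ$ to $K$, with vanishing higher products.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:ring}, $\cB$ is a minimal $A_\infty$-structure $\mu$ on $K$. Suppose that $j\geq3$ and that $\mu_i=0$ for $3\leq i<j$. Then $\mu_j$ is a Hochschild cocycle, defining a class in $\HH^{j,2-j}(K;\ZZ)$.

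Its restriction to $H_{n,m}\otimes\CC$ is a coboundary, by the following standard argument. Theorem~\ref{thm:MS} provides an $A_\infty$-isomorphism $f$ from $\cB_m\otimes\CC$ to its cohomology, and we may assume that $f_1=\mathrm{id}$. If the first nonzero higher component $f_i$ has $i<j-1$, it is a Hochschild cocycle. In characteristic zero the corresponding coderivation exponentiates to an $A_\infty$-automorphism of the cohomology, and composing with its inverse removes $f_i$. After finitely many steps, the $A_\infty$-functor equation says that $\mu_j$ is, up to sign, the coboundary of $f_{j-1}$.

As $m$ varies, the primitives of $\mu_j$ over $H_{n,m}\otimes\CC$ form an inverse system of nonempty finite-dimensional affine spaces, so they have a nonempty limit. Hence $[\mu_j]=0$ in $\HH^{j,2-j}(K;\CC)$. By Theorem~\ref{thm:torsion}, $\mu_j$ has an integral primitive. This defines a formal diffeomorphism over $\ZZ$ which agrees with the identity in arities less than $j-1$ and removes $\mu_j$. The composite of these diffeomorphisms over all $j$ converges, since it stabilizes in each arity.
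\end{proof}

\section{Symplectic Khovanov homology}\label{sec:kh}

In this section we prove Theorem~\ref{thm:kh}. We work in $\cY_{n,2n}$, and write $P_a$ for the projective modules over $H_n$. Let $\cD$ be the triangulated subcategory of the derived Fukaya category generated by the $\eL_a$. Theorem~\ref{thm:limitformal} identifies $\cD$ with the category of dg modules over $H_n$ generated by the $P_a$, and takes $\eL_a$ to $P_a$.

Khovanov \cite{Kh02} associates to $\sigma_i$ an invertible two-term complex of graded $H_n$-bimodules, the cone of the saddle map to the identity. Collapsing the gradings gives an autoequivalence $\Psi_i$ of $\cD$. For a braid word $\beta$, let $\Psi_\beta$ be the corresponding composite. Up to shift, $\Hom^*(P_a,\Psi_\beta P_b)$ is the Khovanov homology, graded by $j-q$, of the link obtained by closing $\beta$ with $a$ and $b$.

If $a$ joins $i$ to $i+1$, then $\Psi_i^{\pm1}P_a$ is a shift of $P_a$. Otherwise, up to shift,
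\begin{equation}\label{eq:cones}
\Psi_iP_a\simeq\mathrm{Cone}\big(P_{a^i}[-1]\to P_a\big),\qquad \Psi_i^{-1}P_a\simeq\mathrm{Cone}\big(P_a[-1]\to P_{a^i}\big),
\end{equation}
where each map generates an infinite cyclic group $\Hom^1$.

\begin{lemma}\label{lem:twist}
Up to shift, $\sigma_i\eL_a\simeq\Psi_iP_a$ over $\ZZ$. Moreover, $\sigma_i$ restricts to an autoequivalence of $\cD$.
\end{lemma}

\begin{proof}
The first claim is clear if $a$ joins $i$ to $i+1$, so suppose that it does not. Over a field, Theorem~\ref{thm:AS}(2) writes $\sigma_i\eL_a$ as the cone of a homogeneous element $f\in HF^*(\eL_{a^i},\eL_a)$. Since $\sigma_i$ fixes $\eL_{a^i}$ up to shift,
\[ \dim HF^*(\eL_{a^i},\sigma_i\eL_a)=\dim HF^*(\eL_{a^i},\eL_a)=2^{n-1}. \]
By the long exact sequence, this dimension also equals $2^n+2^{n-1}-2r$, where $r$ is the rank of the map $HF^*(\eL_{a^i},\eL_{a^i})\to HF^*(\eL_{a^i},\eL_a)$ given by composition with $f$. So $r=2^{n-1}$, and this map is onto. Thus $f$ is a nonzero class of lowest degree, and the claim holds over every field.

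It follows that $\Hom^*(\Psi_iP_a,\sigma_i\eL_a)$ is a shift of $H^*((S^2)^n)$ over every field. The integral group is therefore free, and its generator of lowest degree reduces to an isomorphism over every field. The cone of this generator has a finitely generated endomorphism complex which is acyclic over every field. So the cone is zero, which proves the first claim.

Applying $\sigma_i^{-1}$ to the resulting triangle shows that $\sigma_i^{-1}\eL_a$ also lies in $\cD$.
\end{proof}

\begin{proposition}\label{prop:braid}
For every $\beta\in\Br_{2n}$ and $a\in\Lambda_{2n}$, we have $\beta\eL_a\simeq\Psi_\beta P_a$ up to shift.
\end{proposition}

\begin{proof}
Let $\cG$ be the group of isomorphism classes of triangulated autoequivalences of $\cD$ which send every $P_a$ to a shift of itself. For $g\in\cG$, the shift is the same for all $a$. Indeed, $g$ preserves the graded groups $\Hom^*(P_a,P_b)$, and any two weights in $\Lambda_{2n}$ are joined by a chain of adjacent ones. So $g$ sends a generator of $\Hom^1(P_a,P_{a^i})$ or $\Hom^1(P_{a^i},P_a)$ to a generator. By \eqref{eq:cones}, it fixes each $\Psi_i^{\pm1}P_a$ up to shift. Therefore $\Psi_i^{\mp1}g\Psi_i^{\pm1}\in\cG$; that is, $\Psi_i$ normalizes $\cG$.

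By Lemma~\ref{lem:twist}, $\sigma_i\in\Psi_i\cG$. Since each $\Psi_i$ normalizes $\cG$, the action of $\beta$ lies in $\Psi_\beta\cG$. Evaluating on $P_a$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kh}]
Let $a$ be the nested matching. Up to shift, $\Kh_{symp}(L)$ is $HF^*(\eL_a,\beta\eL_a)$ for a braid $\beta\in\Br_{2n}$ presenting $L$. By Proposition~\ref{prop:braid}, this is $\Kh(L)$, graded by $j-q$, up to an overall shift. The rational homology is nonzero and finite-dimensional, so the shift is zero by Theorem~\ref{thm:AS}(3).

Both theories are computed by finitely generated free complexes. Such complexes are homotopy equivalent when they have isomorphic homology, which gives the statement for other coefficients.
\end{proof}

\section{Symplectic annular Khovanov homology}\label{sec:akh}

In this section we prove Theorem~\ref{thm:akh}. We choose a diagram in which the axis affects only one of the two Lagrangians, and then show that the winding filtration on the module of that Lagrangian is determined by algebra.

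\subsection{The winding filtration as a filtration of modules}

Place the axis at $o=\ell+\frac12\in\RR$, for an integer $\ell$. Let $\Omega$ be the complement in $\CC$ of the closed vertical ray running downwards from $o$. Then $\Omega$ is simply connected and contains all the matchings $c\in\Lambda$. We realize $\Br_{2n}$ by half-twists supported in $\Omega$.

Every annular link $L$ has a bridge diagram of the form $(\beta a,\bar d)$ with $a,d\in\Lambda_{2n}$ and $\beta\in\Br_{2n}$, for some $n$ and $\ell$. To see this, cut $L$ along the half-plane lying over the ray and put the resulting tangle in plat position. The strands which were cut become the arcs of $\bar d$ passing below $o$. We fix such a diagram.

For a weight $\lambda$, let $k(\lambda)$ be the number of labels $\wedge$ minus the number of labels $\vee$ among the first $\ell$ points. The set $\Gamma_k=\{\lambda:k(\lambda)\geq k\}$ is closed upwards. By \ref{K3}, we may filter $P_d$ by the submodules
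\[ F^kP_d=J_{\Gamma_k}P_d . \]
On a basis element $(c,\lambda,d)$ with $c\in\Lambda_{2n}$, the number $k(\lambda)$ counts the essential circles labelled $x$ minus those labelled $1$. So this is the combinatorial annular filtration.

On the symplectic side, consider the Yoneda module $N=CF(-,\eL_{\bar d})$, restricted to the Lagrangians of matchings in $\Omega$. The intersection number of a polygon with $D_o$ is the winding number of $\prod_i(z_i-o)$ along its boundary. This function has a single-valued logarithm over $\Omega$. Hence the intersection number is the signed number of times that points cross the ray along the boundary component on $\eL_{\bar d}$.

In particular, polygons with no boundary on $\eL_{\bar d}$ miss $D_o$. For a polygon contributing to $N$ whose input and output correspond to $\lambda$ and $\lambda'$ under \eqref{eq:generators}, we have
\[ 2\,u\cdot D_o=k(\lambda')-k(\lambda). \]
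To check the sign, consider a single arc passing above $o$ and its reflection. With our conventions, the bigon between them has its input at the left endpoint and its output at the right endpoint, and both sides of the equation equal two.

By positivity of intersections, the winding filtration is thus a finite filtration of $N$ by $A_\infty$-submodules $F^kN$. The group $F^kN(\eL_c)$ is spanned by the generators $\lambda\in\Gamma_k$ with $c\preceq\lambda\succeq d$, and its differential is zero.

All of this makes sense in every $\cY_{n,m}$. Regard $\eL_{\bar d}$ as one further object, keeping only the morphisms into it. By the last statement of Lemma~\ref{lem:local}, the construction of Section~\ref{subsec:limit} then produces a filtered module over $\cB$, which extends the given module over $\cB_{2n}$. By Theorem~\ref{thm:limitformal}, we may view it as a filtered $A_\infty$-module over $K$, which we still call $N$. Forgetting the filtration, $N\simeq P_d$, because $\eL_{\bar d}\simeq\eL_d$ for a suitable grading.

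\subsection{Uniqueness of the filtration}

\begin{proposition}\label{prop:tower}
In the derived category of dg modules over $K$, the isomorphism $N\simeq P_d$ extends to compatible isomorphisms of exact triangles
\[ \big(F^{k+1}N\to F^kN\to\gr^kN\big)\simeq\big(F^{k+1}P_d\to F^kP_d\to\gr^kP_d\big). \]
\end{proposition}

\begin{proof}
Let $\cD_k$ be the localizing subcategory generated by the $P_c$ with $c\in\Gamma_k$. Its right orthogonal $\cD_k^\perp$ consists of the modules whose cohomology is killed by all of these $e_c$. If $c\in\Gamma_k$, then every $\lambda\succeq c$ also lies in $\Gamma_k$. So both $N/F^kN$ and $P_d/F^kP_d$ lie in $\cD_k^\perp$.

The cohomology of $F^kN$ is therefore a submodule of $H^*(N)=P_d$ containing $e_cP_d$ for all $c\in\Gamma_k$. Hence it contains $F^kP_d$. At each weight, these two submodules are direct summands of the underlying abelian group, and by \eqref{eq:generators} they have the same rank. Thus $H^*(F^kN)=F^kP_d$.

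By \ref{K3}, the module $F^kP_d$ is filtered by shifts of cell modules $V(\lambda)$ with $\lambda\in\Gamma_k$. The kernel of $P_\lambda\to V(\lambda)$ is filtered by cell modules of larger weight. So $F^kP_d$ has a resolution, possibly infinite, by sums of shifts of the $P_c$ with $c\in\Gamma_k$. A projective resolution of the cohomology of a dg module lifts to a semi-free resolution of the module with the same terms. It follows that both $F^kP_d$ and $F^kN$ lie in $\cD_k$.

Thus $F^kN\to N$ and $F^kP_d\to P_d$ are both maps from an object of $\cD_k$ with cone in $\cD_k^\perp$. Such a map is unique up to unique isomorphism. This gives isomorphisms $F^kN\simeq F^kP_d$, which are compatible as $k$ varies because $\cD_{k+1}\subseteq\cD_k$. They extend uniquely to the cones, since $\gr^kN$ and $\gr^kP_d$ lie in $\cD_{k+1}^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:akh}]
Restrict the isomorphisms of Proposition~\ref{prop:tower} to $H_n$, and return to $\cY_{n,2n}$. By Proposition~\ref{prop:braid}, the object $\eL_{\beta a}$ is isomorphic, up to shift, to a twisted complex of the $\eL_c$ representing $\Psi_\beta P_a$. All of these Lagrangians lie over $\Omega$, so each module $F^kN$ takes quasi-isomorphic values on the two objects. We obtain quasi-isomorphisms, with a common shift and compatible with the exact triangles,
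\[ F^kCF(\eL_{\beta a},\eL_{\bar d})\simeq\hom(\Psi_\beta P_a,F^kP_d). \]

The left side is the filtered complex defining $\AKh_{symp}(L)$. To identify the right side, write $\Psi_\beta P_a$ as the total complex of its cube of resolutions. Each vertex is a module $P_c$ tensored with one copy of $\ZZ[x]/(x^2)$ for each closed circle. These circles lie in $\Omega$, so they are inessential. Therefore $\hom(\Psi_\beta P_a,P_d)$ is the Khovanov complex of our diagram, and the subcomplexes $\hom(\Psi_\beta P_a,F^kP_d)$ form its annular filtration.

The two filtered complexes thus have isomorphic exact couples, with any coefficients, up to overall shifts in $i$ and $k$. Comparing total homologies and using Theorem~\ref{thm:kh} shows that the shift in $i$ is zero. The total rank of $\AKh(L;k)$ is symmetric under $k\mapsto-k$ \cite{GLW}, and the same symmetry normalizes the winding grading. So the shift in $k$ is zero as well.
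\end{proof}

\end{document}
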